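\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bX}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}
\newcommand{\CL}{\mathcal L}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Nodal domains of Maass forms]{Random waves and nodal domains of Maass forms on compact arithmetic surfaces}
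\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming a Lindel\"of hypothesis, Ghosh, Reznikov and Sarnak showed that a Hecke--Maass form on an arithmetic surface with a reflection has at least a small power of its eigenvalue $\lambda$ many nodal domains. We determine this number asymptotically for all Hecke--Maass forms on a compact Shimura curve over $\Q$, with no hypothesis and no symmetry. It is $(c+o(1))\,\mathrm{Area}\cdot\lambda/4\pi$, where $c$ is the Nazarov--Sodin constant. The count is deduced from Berry's random wave conjecture, which we prove for these forms. The tools are the positivity of the Hecke operators, the large sieve, decoupling, and joinings of stationary solutions of the Helmholtz equation.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{GRS1,GRS2} Ghosh, Reznikov and Sarnak studied the number $N(\phi)$ of nodal domains of a Hecke--Maass form which is even under a reflection. Under the Lindel\"of hypothesis they showed in \cite{GRS2} that $\gg\lambda^{1/27-\eps}$ of the domains are \emph{inert}, that is, preserved by the reflection. The others are called \emph{split}. Following Bogomolny and Schmit \cite{BS}, they expected the number of split domains to be asymptotic to a specific multiple of $\lambda$, but had no way of producing any (\cite{GRS2}, Remark 1.5). The purpose of this paper is to prove that asymptotic formula.

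Let $\Gamma_0\subset G=\mathrm{PSL}_2(\R)$ be the group of units of norm one of an Eichler order in an indefinite quaternion division algebra over $\Q$. Let $\Gamma$ be a discrete group containing $\Gamma_0$ and put $\bX=\Gamma\backslash\mathbb H$. An example is the $(2,4,6)$ triangle group considered in \cite{GRS2}. A \emph{Hecke--Maass form} is a real function $\phi$ on $\bX$ which is an eigenfunction of the Laplacian, with eigenvalue $\lambda=\frac14+t^2$, and of the Hecke operators of $\Gamma_0$ at the primes not dividing the discriminant or the level. We normalize $\phi$ to have mean square one.

A point $g$ of $Z=\Gamma_0\backslash G$ is an orthonormal frame. It defines normal coordinates $\exp_g$, and we put
\[
\phi_g(x)=\phi(\exp_g(x/t)),\qquad x\in\R^2 .
\]
When $g$ is uniformly distributed this is a random smooth function on the plane. The \emph{random wave} is the centred stationary Gaussian field with covariance $J_0(|x-y|)$. Berry's conjecture \cite{Be}, as formulated in \cite{ABL,In}, says that $\phi_g$ converges in law to the random wave. Nazarov and Sodin \cite{NS} proved that the random wave has $c/4\pi$ bounded nodal domains per unit area, with $c>0$.

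The proof has three steps, which we state in the order in which they are carried out. Section 2 collects some preliminaries. The first step, in Section 3, is the arithmetic one. We say that a function on $Z$ has \emph{frequency at most $k$} if it is a combination of eigenfunctions of the Laplacian of $Z$ with eigenvalues at most $k^2$.

\begin{theorem}\label{thmA}
For every $\alpha>0$ there is a $\beta>0$ with the following property. If $\Psi$ is a Hecke eigenfunction on $Z$ of frequency at most $k$, and $E\subset Z$ has measure at most $k^{-\alpha}$, then
\[
\|\Psi\|_{L^2(E)}\ll_\alpha k^{-\beta}\|\Psi\|_{L^2(Z)}.
\]
\end{theorem}

In Section 4 we combine this with the geodesic flow to carry Lindenstrauss's quantum unique ergodicity (QUE) theorem \cite{Li} down to the scale of the wavelength.

\begin{theorem}\label{thmB}
As $\lambda\to\infty$ the laws of $\phi_g$ are tight in $C^\infty(\R^2)$. Every limit is stationary, and almost every one of its ergodic components has covariance $J_0(|x-y|)$.
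\end{theorem}

This concerns second moments only. In Sections 5 and 6, which use no arithmetic, we show that they suffice.

\begin{theorem}\label{thmC}
A real ergodic stationary field on $\R^2$ with covariance $J_0(|x-y|)$ is Gaussian.
\end{theorem}

The domains are counted in Section 7, and this gives the main result of the paper.

\begin{theorem}\label{main}
Let $\phi$ run through any sequence of Hecke--Maass forms on $\bX$ with $\lambda\to\infty$. Then $\phi_g$ converges in law to the random wave, and
\[
N(\phi)\sim c\,\frac{\Area(\bX)}{4\pi}\,\lambda .
\]
More generally, an open set $\mathcal U\subset\bX$ whose boundary has measure zero contains $(c+o(1))\Area(\mathcal U)\lambda/4\pi$ nodal domains. If the forms are even under a reflection of $\bX$, then $N_{\rm split}(\phi)\sim N(\phi)$.
\end{theorem}

\begin{remark}\

\noindent(a). In particular Courant's upper bound has the correct order of magnitude for every Hecke--Maass form on $\bX$. It also follows that the values of $\phi$ are asymptotically standard Gaussian, that $\phi>0$ on asymptotically half of $\bX$, and that $\|\phi\|_\infty\to\infty$.

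\noindent(b). The proof gives no rate of convergence, and no lower bound for the number of inert domains. We do not treat the quaternion algebras over other totally real fields which are allowed in \cite{GRS2}.

\noindent(c). Theorem \ref{thmC} is of the same type as the theorem of Foia\c s and Str\u atil\u a \cite{FS} on processes with spectrum in a Kronecker set. Its analogue for a parabola is false, as the theta process \cite{CM} shows. The property of the circle which makes the difference is isolated in the proof of Proposition \ref{algebra}.
\end{remark}

We close with some other work on the problem. For surfaces with a reflection, Jung and Zelditch \cite{JZ} showed that $N(\phi)\to\infty$ along a subsequence of density one, and Jang and Jung \cite{JJ} showed this along every sequence satisfying QUE. On the modular surface Zenz \cite{Ze} has recently obtained $\gg\lambda^{1/12-\eps}$ inert domains meeting a compact segment, unconditionally, and the fourth moment is studied by Ki \cite{Ki} and Zhu \cite{Zh}. The passage from local Gaussian statistics to nodal counts of individual eigenfunctions goes back to Bourgain's work on the torus \cite{Bo}; see also \cite{In}.

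\section{Preliminaries}

\subsection{Analysis on $Z$}
We give $Z$ its invariant probability measure and write $\|\cdot\|$ for the $L^2$-norm. A function has \emph{type} $m$ if rotating the frame by $\vartheta$ multiplies it by $e^{im\vartheta}$. The component of type $m$ of $f$ is $f_m$. Let $\eta_+$ and $\eta_-=\overline{\eta_+}$ be the raising and lowering operators, so that $X=\eta_++\eta_-$ generates the geodesic flow $g\mapsto ga_s$. If $\mathcal C$ is the Casimir operator and $\Delta_Z$ the Laplacian of $Z$, then on functions of type $m$
\begin{equation}\label{casimir}
-4\eta_\mp\eta_\pm=\mathcal C+m(m\pm1),\qquad \Delta_Z=\mathcal C+2m^2 .
\end{equation}
The Hecke operators $T_n$, normalized by the factor $n^{-1/2}$, commute with $G$ and preserve positivity.

Put $s=\frac12+it$. The form $\phi=\Phi_0$ generates orthonormal Hecke eigenfunctions $\Phi_m$ of type $m$, with
\begin{equation}\label{ladder}
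2\eta_\pm\Phi_m=(s\pm m)\Phi_{m\pm1}.
\end{equation}

\subsection{The flat model}
Write $\xi=e^{i\vartheta}$ for points of the unit circle $S^1$, which carries its uniform probability measure. Let $\chi\mapsto\Phi[\chi]$ be the isometry $L^2(S^1)\to L^2(Z)$ taking $e^{im\vartheta}$ to $\Phi_m$. For smooth $\chi$ put
\[
u_\chi(g;x)=\Phi[\chi e^{ix\cdot\xi}](g),\qquad x\in\R^2,
\]
and write $u_m$ when $\chi=e^{im\vartheta}$. For almost every $g$ this is a tempered function of $x$ with spectrum in the support of $\chi$. Its mean square over $g$ is $\|\chi\|^2$ for every $x$.

Identify $\R^2$ with $\C$ and let $Y_x=\bar x\eta_++x\eta_-$, so that $\phi_g(x)=\Phi_0(g\exp(Y_x/t))$. By \eqref{ladder}, $Y_x/t$ acts on $\chi$ as multiplication by $ix\cdot\xi$, up to an error of norm $O(|x|\,\|\chi\|_{H^1}/t)$. Duhamel's formula gives, in $L^2(Z)$,
\begin{equation}\label{flat}
u_\chi(g;x)=\Phi[\chi](g\exp(Y_x/t))+O\big((1+|x|)^2\|\chi\|_{H^1}/t\big).
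\end{equation}

\subsection{Two properties of the circle}\label{circle}
The following facts underlie the $L^4$ estimates of Fefferman \cite{Fe} and Zygmund \cite{Zy}.
\begin{itemize}
\item[(i)] A non-zero vector is a sum of two unit vectors in at most one way, up to order.
\item[(ii)] Let $I,J$ be arcs with $\mathrm{dist}(I,J\cup-J)\ge\alpha$. Then the $\eps$-neighbourhoods of $I-I$ and $J-J$ meet only within $O(\eps/\alpha)$ of the origin.
\end{itemize}
For (ii), note that every chord of an arc is parallel to one of its tangents.

\section{Non-concentration of Hecke eigenfunctions}

Let $\mathbf H(\alpha)$ denote the assertion of Theorem \ref{thmA} for a given $\alpha$. Since $\|\Psi\|_\infty\ll k^{3/2}\|\Psi\|$, we have $\mathbf H(4)$. We shall show that $\mathbf H(\alpha)$ implies $\mathbf H((1-c_0)\alpha)$ for an absolute $c_0>0$. The idea is that the peaks of $|\Psi|$ must correlate with the few automorphic representations whose Hecke eigenvalues show little cancellation. Moreover, after $\Psi$ has been cut into suitable pieces, $|\Psi|$ has much lower frequency than $\Psi$.

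\subsection{Positivity and the large sieve}
Let $V$ run over the joint eigenspaces of the Hecke operators in $L^2(Z)$, with eigenvalues $\lambda_V(n)$. We write $\E_\ell$ for the average over the primes $\ell\in[P,2P]$.

\begin{lemma}\label{sieve}
Fix $0<\epsilon<1$ and $0<\eta<\frac1{10}$, and let $P=k^\epsilon$. Among the $V$ containing a non-zero function of frequency at most $k$, at most $O_{\epsilon,\eta}(k^{C\eta})$ satisfy
\[
|\E_\ell\,\lambda_V(\ell)|\ge P^{-\eta}\quad\text{or}\quad|\E_\ell\,\lambda_V(\ell^2)|\ge P^{-\eta}.
\]
Here $C$ is absolute.
\end{lemma}

\begin{proof}
Apart from the constants, each $V$ corresponds by Jacquet--Langlands to a cuspidal representation $\pi$ of $\mathrm{PGL}_2$, of bounded level and analytic conductor $O(k^2)$. At a prime where the algebra ramifies, $\pi$ is a twist of the Steinberg representation. So $\pi$ is not dihedral and $\mathrm{sym}^2\pi$ is cuspidal \cite{GJ}. By \cite{Ram}, $\mathrm{sym}^2\pi$ determines $\pi$ up to a quadratic twist, and hence up to $O(1)$ choices.

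We use the large sieve of Thorner and Zaman (\cite{TZ}, Theorem 1.1). If $\pi'$ runs over the cuspidal representations of $\mathrm{GL}_2$ or $\mathrm{GL}_3$ of conductor at most $Q$, and $N$ exceeds a certain fixed power of $Q$, then
\[
\sum_{\pi'}\Big|\sum_{n\le N}a_n\lambda_{\pi'}(n)\Big|^2\ll_\eps N^{1+\eps}\sum|a_n|^2,
\]
where $n$ is restricted to be prime to the level of $\pi'$.

Let $\pi'$ be $\pi$ or $\mathrm{sym}^2\pi$, according to which inequality holds. Let $m$ be the least integer for which $N=(2P)^m$ is admissible, and let $a_n$ be the indicator function of the products of $m$ distinct primes from $[P,2P]$. We have $|\lambda_{\pi'}(\ell)|\ll P^{7/32}$ by \cite{KS}. Hence Newton's identities give
\[
\sum a_n\lambda_{\pi'}(n)=\frac{1+o(1)}{m!}\Big(\sum_\ell\lambda_{\pi'}(\ell)\Big)^m,
\]
which has modulus $\gg N^{1-\eta-\eps}$. So there are $\ll N^{2\eta+3\eps}$ such $\pi'$, and $N\ll k^{O(1)}$.
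\end{proof}

\begin{lemma}\label{positivity}
Assume $\mathbf H(\alpha)$ and let $0<\epsilon<1$. There is a $\beta'>0$ such that every Hecke eigenfunction with $\|\Psi\|\le1$ and $\|\nabla|\Psi|\,\|\le k^{1-\epsilon}$ satisfies
\[
\big\|(|\Psi|-k^{\alpha/2})_+\big\|\ll k^{-\beta'}.
\]
\end{lemma}

\begin{proof}
Let $f=(|\Psi|-k^{\alpha/2})_+$. It vanishes off a set of measure at most $k^{-\alpha}$, and $\|\nabla f\|\le k^{1-\epsilon}$. Let $\beta$ be given by $\mathbf H(\alpha)$, and put
\[
P=k^{\min(\epsilon,\beta)/2},\qquad \mathcal A=\E_\ell(T_\ell+T_{\ell^2}).
\]
Then $\|\mathcal A\|\ll P$. The Hecke relation $\lambda(\ell^2)=\lambda(\ell)^2-1$ gives $|\lambda(\ell)|+|\lambda(\ell^2)|\ge1$. By positivity, $|\Psi|\le\mathcal A|\Psi|$ pointwise. Therefore
\[
\|f\|^2\le\langle|\Psi|,f\rangle\le\langle|\Psi|,\mathcal Af\rangle\le\|\mathcal Af\|.
\]

The part of $f$ of frequency above $k$ has norm at most $k^{-\epsilon}$. Decompose the rest into the spaces $V$. By $\mathbf H(\alpha)$ and duality, each component has norm $O(k^{-\beta})$. Choose $\eta$ so that Lemma \ref{sieve} leaves $O(k^{\beta/2})$ exceptional spaces. On the others $|\mathcal A|\le2P^{-\eta}$. Hence
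\[
\|\mathcal Af\|\ll Pk^{-\epsilon}+Pk^{\beta/4-\beta}+P^{-\eta}.\qedhere
\]
\end{proof}

\subsection{Decoupling}
The symbol of $\mathcal C$ is an invariant quadratic form on the dual of the Lie algebra of $G$. In suitable coordinates it is $Q(\zeta)=\zeta_+\zeta_-+\zeta_0^2$.

\begin{lemma}\label{conj}
Let $B$ be a symmetric convex set of diameter $O(1)$ on which $|Q|\ll\delta$, where $\delta\le1$. Then some $h\in G$ with $\|\Ad h\|\ll\delta^{-1/2}$ maps $B$ into a ball of radius $O(\delta^{1/2})$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a longest vector of $B$. We may assume that its length $r$ exceeds $\delta^{1/2}$. After a rotation, $\zeta_0=0$ and $|\zeta_+|\asymp r$, so that $|\zeta_-|\ll\delta/r$. For $\zeta'\in B$, polarization gives $|\zeta_+\zeta'_-+\zeta_-\zeta'_+|\ll\delta$. Hence $|\zeta'_-|\ll\delta/r$, and then $|\zeta_0'|\ll\delta^{1/2}$. Now apply the diagonal element which multiplies $\zeta_+$ by $\delta^{1/2}/r$.
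\end{proof}

We use the decoupling theorem of Guth, Maldague and Oh (\cite{GMO}, Theorem 1.2), which extends that of Bourgain and Demeter \cite{BD}. Fix a smooth compact piece of surface in $\R^3$ and $\eps>0$. For each $\delta>0$ there is a family of boxes $B$, lying within $O_\eps(\delta)$ of the surface and overlapping at most $O_\eps(\delta^{-\eps})$ times, such that
\begin{equation}\label{dec}
\|f\|_p\ll_\eps\delta^{-\eps}\Big(\sum_B\|\psi_B(D)f\|_p^2\Big)^{1/2},\qquad 2\le p\le4,
\end{equation}
for all $f$ with spectrum within $\delta$ of the surface. Here $\psi_B$ is a smooth cutoff to $B$, and $D=-i\nabla$.

We need \eqref{dec} for $f$ with spectrum in
\[
\Sigma=\{|\zeta|\le1,\ |Q(\zeta)-\mu|\le\delta\},
\]
uniformly in $|\mu|\le1$, with boxes on which $|Q-\mu|\ll\delta$. This follows from two applications of the theorem. Put $\delta_1=\max(\delta,|\mu|)$. Apply it first to the cone $Q=0$, in each dyadic shell outside a ball of radius $O(\delta_1^{1/2})$; that ball is kept as one more piece. On each resulting box, and so on its symmetric convex hull, $|Q|\ll\delta_1$. If $|\mu|\le\delta$ we are done. Otherwise Lemma \ref{conj} and a dilation by $|\mu|^{-1/2}$ carry each piece to within $O(\delta/|\mu|)$ of a fixed compact part of $Q=\pm1$, where we apply the theorem again. In all there are $O(\delta^{-C})$ cutoffs, and they are smooth at scale $\delta^{C}$.

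\subsection{Proof of Theorem \ref{thmA}}
Assume $\mathbf H(\alpha)$. Let $\Psi$ be a Hecke eigenfunction of norm one and frequency at most $k$. By strong multiplicity one it is an eigenfunction of $\mathcal C$. For a small absolute constant $c_1>0$ put
\[
\delta=k^{-c_1},\qquad \tilde k=k\delta^{-1/4},\qquad L=k^{1/5},
\]
and write the eigenvalue of $\mathcal C$ as $\mu\tilde k^2$. Fix a bump function $w$ on the Lie algebra and put
\[
f_g(Y)=\Psi(g\exp(Y/\tilde k))\,w(Y/L).
\]
We measure such functions using $dg\,dY/L^3$.

On the support of $f_g$ the invariant vector fields differ from constant ones by $O(L/k)$. Hence, in mean square, $(Q(D)-\mu)f_g=O(1/L)$ and $Df_g=O(\delta^{1/4})$. So $f_g$ is within $O(\delta^{1/4})$ of a smooth Fourier truncation of itself to $\Sigma$. Define
\[
\Psi_B(g)=\int_{|Y|\le\sqrt L}\check\psi_B(-Y)\,\Psi(g\exp(Y/\tilde k))\,dY .
\]
This is again a Hecke eigenfunction. By the Campbell--Hausdorff formula,
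\begin{equation}\label{pieces}
\psi_B(D)f_g(Y)=\Psi_B(g\exp(Y/\tilde k))\,w(Y/L)+O\big(\delta^{-C}(L^{-1/2}+L^2/k)\big)
\end{equation}
in mean square, and likewise for the first derivatives. We take $c_1$ so small that this error is $O(k^{-1/20})$, even after multiplication by $\delta^{-1}$ and by the number of boxes.

All these errors save a power of $k$ in $L^2$ and are $O(k^C)$ in $L^\infty$. They are therefore harmless in $L^p$ if $p>2$ is close enough to $2$. Put $b_B=\|\Psi_B\|+k^{-1/20}$. By \eqref{dec}, Minkowski's inequality and Plancherel's theorem,
\begin{equation}\label{decZ}
\|\Psi\|_p\ll k^\eps\Big(1+\sum_B\|\Psi_B\|_p^2\Big)^{1/2},\qquad \sum_B b_B^2\ll k^\eps .
\end{equation}

By the parallelogram law $|Q|\ll\delta$ on $B-B$, so Lemma \ref{conj} applies to $B-B$. Together with \eqref{pieces} it provides a right translate $\Psi_B'$ of $\Psi_B$, and a real linear form $\zeta_B$, such that
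\[
\|(Y-i\zeta_B(Y))\Psi_B'\|\ll\tilde k\delta^{1/2}b_B\qquad(|Y|\le1).
\]
Hence $\|\nabla|\Psi_B'|\,\|\ll k^{1-c_1/4}b_B$.

Apply Lemma \ref{positivity} to $\Psi'_B/b_B$, with $k'=k^{1-c_1/8}$ in place of $k$. Since $\Psi_B/b_B$ is $O(k^C)$ in $L^\infty$, for $p$ close enough to $2$ we get
\[
\|\Psi_B\|_p\ll k'^{\,\alpha(1/2-1/p)}b_B .
\]
Fix such a $p$, and then take $\eps$ small in \eqref{decZ}. H\"older's inequality $\|\Psi\|_{L^2(E)}\le|E|^{1/2-1/p}\|\Psi\|_p$ now gives $\mathbf H((1-c_1/10)\alpha)$. Iteration proves the theorem. \qed

\section{Equidistribution at the scale of the wavelength}

\subsection{The microlocal lift}
Fix $0<\gamma\le\frac1{100}$, and put $N=[t^\gamma]$ and $k_1=N^{1/20}$. With $q_{a,b}=\Phi_a\overline{\Phi_b}$, let
\[
F=\frac1N\Big|\sum_{a=1}^N\Phi_a\Big|^2=\frac1N\sum_{a,b=1}^Nq_{a,b}.
\]
This is the squared modulus of a Hecke eigenfunction of norm one and frequency at most $2t$. From \eqref{ladder},
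\begin{align*}
2\eta_+q_{a,b}+2\eta_-q_{a+1,b-1}&=(a+b)(q_{a+1,b}-q_{a,b-1}),\\
it(q_{a+1,b}-q_{a,b-1})&=2\eta_+q_{a,b}+O(N),
\end{align*}
with the error measured in $L^1$. Replacing $q_{a,b}$ by $q_{a+1,b-1}$ changes $F$ by $O(N^{-1/2})$ in $L^1$. Summing over $a$ and $b$, we get
\begin{equation}\label{transport}
|\langle F,Xh\rangle|\ll N^{-1/2}\|h\|_{C^1}.
\end{equation}

The next lemma is a form of velocity averaging \cite{GLPS}. Let $\Pi_k$ be the projection onto frequencies at most $3k$.

\begin{lemma}\label{averaging}
Let $h$ have type $m$ and frequencies in $[k/2,2k]$, with $\|h\|\ll1$. If $|m|\le k/10$ and $1\le M\le k/10$, then
\[
|\langle f,h\rangle|\ll M^{-1/2}\|\Pi_kf\|+M^{1/2}k^{-1}\|\Pi_kXf\|.
\]
\end{lemma}

\begin{proof}
We may project $f$ to the part of $L^2(Z)$ where $k^2/5\le\mathcal C\le4k^2$. We have $(Xf)_{n+1}=\eta_+f_n+\eta_-f_{n+2}$. So \eqref{casimir} gives, for $|n|\le k$,
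\[
\|f_n\|\le(1+C/k)\|f_{n+2}\|+Ck^{-1}\|(Xf)_{n+1}\|.
\]
Hence $\|f_m\|\ll\|f_{m+2j}\|+M^{1/2}k^{-1}\|\Pi_kXf\|$ for $0\le j\le M$. Now average over $j$.
\end{proof}

Fix a small $r_0>0$. For each integer $T\ge0$, cover $Z$ with bounded multiplicity by \emph{$T$-boxes}. These have size $r_0$ along the flow and $r_0e^{-T}$ along the two horocycles. Put $T_1=\lceil\log k_1\rceil$. The proof of the following lemma uses a covering argument in the manner of Ornstein and Weiss \cite{OW}.

\begin{lemma}\label{frostman}
Let $\delta>0$. For large $t$ we can write $F=F'+F''$, where $F',F''\ge0$, $\int F''\le\delta$, and $\int_BF'\ll_\delta e^{-3T/2}$ for every $T$-box $B$ with $T\le T_1$.
\end{lemma}

\begin{proof}
Call a $T$-box \emph{heavy} if $\int_BF>e^{-3T/2}$. There are $O(e^{3T/2})$ of these. Let $\mathcal B$ be the union of the heavy boxes with $T_0\le T\le T_1$. It suffices to show that $\int_{\mathcal B}F\le\delta$ for a suitable $T_0=T_0(\delta)$.

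Choose a function $0\le\chi\le1$ which equals one on $\mathcal B$, is supported in the doubled heavy boxes, and has $\|\chi\|_{C^1}\ll e^{T_1}$. Let
\[
E=\Big\{g:\sum_{0\le n<T_1}\chi(ga_n)\ge\delta T_1/2\Big\}.
\]
By \eqref{transport}, $\int\chi F\le\delta/2+\int_EF+o(1)$. In view of Theorem \ref{thmA}, it remains to show that $|E|$ is at most a negative power of $t$.

Let $g\in E$. For at least $\delta T_1/2$ values of $n$, the point $ga_n$ lies in a doubled heavy $T(n)$-box. By Vitali's lemma we can select disjoint windows $[n-T(n),n+T(n)]$ with $\sum T(n)\ge\delta T_1/18$. They lie in $[-T_1,2T_1]$ and number $O(T_1/T_0)$. So there are $\exp(O(T_1T_0^{-1}\log T_0))$ possible systems of windows.

Fix one such system. The orbit of $g$ during $[-T_1,2T_1]$ is determined to within $O(r_0)$ by one of $O(e^{3T(n)/2})$ choices for each window, and one of $O(e^{l})$ choices for each gap of length $l$. Each sequence of choices confines $g$ to a set of measure $O(e^{-3T_1})$. Thus
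\[
|E|\le\exp\big(O(T_1T_0^{-1}\log T_0)-\delta T_1/36\big),
\]
which is sufficient when $T_0$ is large.
\end{proof}

\begin{proposition}\label{meso}\
\begin{itemize}
\item[(a)] For each fixed $m$, $\|F_m-\delta_{m0}\|_1\to0$.
\item[(b)] There is a $c_2=c_2(\gamma)>0$ such that $\|F_m(\cdot\,g)-F_m\|_1\ll t^{-c_2}$ whenever $|m|\le 2t^{c_2}$ and $g\in G$ is within $t^{-1/2}$ of the identity.
\end{itemize}
\end{proposition}

\begin{proof}
We test $F$ against a function $h$ of type $m$, where $|h|\le1$ and $|m|\le k_1/10$. Let $h=\sum h^k$ be a smooth dyadic decomposition with respect to $\sqrt{\Delta_Z}$. Its partial sums are uniformly bounded, and $\|h^k\|_{C^1}\ll k$. For $\rho\le1$, let $A_\rho$ be a smooth even average along the flow over $|s|\le\rho$. By \eqref{transport},
\[
\langle F,h^k\rangle=\langle A_\rho F,h^k\rangle+O(\rho kN^{-1/2}).
\]

The terms with $k>t^2$ contribute $O(1/t)$, because $\|\nabla F\|_1\ll t$. For $k_1\le k\le t^2$ take $\rho=k_1/k$. By Theorem \ref{thmA}, the set where $F>k_1^{1/2}$ carries a mass which is at most a negative power of $t$. The rest of $F$ has $L^2$-norm at most $k_1^{1/4}$. It contributes $O(k_1^{-1/4})$, by Lemma \ref{averaging} with $M=k_1/10$. So, up to a negative power of $t$ in $L^1$, the function $F_m$ equals its smooth truncation at frequency $k_1$. This proves (b).

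For (a), fix $\delta>0$ and a large $K$, and consider the terms with $K\le k<k_1$. Take $\rho=1$ and apply Lemma \ref{frostman}. The total contribution of $F''$ is $O(\delta)$. Let $f=A_1F'$. Both $|f|$ and $|Xf|$ have mass $O_\delta(k^{-5/2})$ on every ball of radius $1/k$. The Gaussian bound for the heat kernel therefore gives
\[
\|\Pi_kf\|^2\ll\langle e^{-\Delta_Z/k^2}f,f\rangle\ll_\delta k^{1/2},
\]
and the same for $Xf$. By Lemma \ref{averaging} with $M=k/10$, we get $\langle f,h^k\rangle\ll_\delta k^{-1/4}$.

Finally, $\sum_{k<K}h^k$ lies in a bounded subset of a fixed finite-dimensional space, and $F\to1$ weakly by Lindenstrauss's theorem \cite{Li}. Now let $t\to\infty$, then $K\to\infty$, and then $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Tightness follows from elliptic regularity. By \eqref{flat}, the fields $\phi_g$ and $u_0(g;\cdot)$ have the same limits, and these are stationary solutions of the Helmholtz equation.

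For a Schwartz function $\varphi$ of integral one put $\varphi_r(x)=r^{-2}\varphi(x/r)$. Choose $\varphi$ with $\hat\varphi=1$ on the unit disc and $\hat\varphi=0$ outside the disc of radius $2$. If $\chi$ is a trigonometric polynomial, then $u_\chi$ is obtained from $u_0$ by a differential operator. By the ergodic theorem, it is enough to prove for each such $\chi$ that
\begin{equation}\label{goal}
(|u_\chi|^2*\varphi_r)(0)\to\|\chi\|^2\quad\text{in probability, as $t\to\infty$ and then $r\to\infty$.}
\end{equation}

The difference $u_{m+1}\bar u_{n+1}-u_m\bar u_n$ is a first derivative of $u_m\bar u_{n+1}$. So after convolution with $\varphi_{N^2}$, we may shift both indices by up to $2N$ at a cost of $O(1/N)$. With \eqref{flat} and Proposition \ref{meso}(b), and after decreasing $c_2$, this gives in $L^1(Z)$
\begin{equation}\label{localavg}
(u_m\bar u_n*\varphi_{N^2})(x)=F_{m-n}(g)+O(t^{-c_2})\qquad(|m|,|n|\le t^{c_2},\ |x|\le N^3).
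\end{equation}
This formula holds for any Schwartz function $\varphi$ of integral one. By Proposition \ref{meso}(a), the limit in \eqref{goal} is therefore correct for $r=[t^\gamma]^2$, however small the fixed $\gamma$ is.

Now take $\gamma=\frac1{100}$, and put
\[
\theta=t^{-c_2/10},\qquad R_1=N^2,\qquad R_2=R_1/\theta,\qquad r_1=[\theta^{-1/4}]^2 .
\]
By what was just said, it remains to show that $\mathcal D_g(0)$ is small in probability, where
\[
\mathcal D_g=|u_\chi|^2*(\varphi_r-\varphi_{r_1}).
\]

Split $\chi=\sum_I\chi_I$ by a smooth partition of unity into arcs $I$ of length $\asymp\theta$. Put
\[
e_I=\int_{S^1}|\chi_I|^2\sum_mF_m(g)e^{-im\vartheta}\ \ge0 .
\]
The Fourier coefficients of $\chi_I$ beyond $\theta^{-2}$ are negligible. Apply \eqref{localavg} with a positive test function, and sum the errors over the points of $R_1\mathbb Z^2$ with a weight decaying at scale $R_2$. We find that for all $g$ outside a set of measure $o(1)$, the mean of $|u_{\chi_I}|^2$ over the disc $B(x,R_1)$ is
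\begin{equation}\label{uniform}
\ll(e_I+\theta^2)(1+|x|/R_2)^{10}\qquad\text{for all $I$ and $x$.}
\end{equation}

Let $w$ be a Schwartz function with spectrum in the unit disc and $w(0)=1$. Put $v_I(x)=w(x/R_2)u_{\chi_I}(x)$. Only the pairs with $1/(2r_1)\le\mathrm{dist}(I,J)\le3/r$ contribute to
\[
\mathcal D'_g=\sum_{I,J}v_I\bar v_J*(\varphi_r-\varphi_{r_1}).
\]
For these pairs the spectra of the $v_I\bar v_J$ have bounded overlap. Indeed, if such a difference $\xi-\xi'$ is known to within $O(1/R_2)$, then $\xi$ and $\xi'$ are known to within $O(r_1/R_2)$, up to two possibilities. By \S\ref{circle}(ii) and \eqref{uniform},
\[
\int|v_I|^2|v_J|^2=\int(|v_I|^2*\varphi_{R_1})\,|v_J|^2\ll R_2^2(e_I+\theta^2)(e_J+\theta^2).
\]

By Proposition \ref{meso}(a), with probability $1-o(1)$ the sum of the $e_I$ over any arc of length $6/r$ is $O(1/r)$. Hence $\int|\mathcal D'_g|^2\ll R_2^2/r$. Also $\mathcal D'_g(x)$ differs from $|w(x/R_2)|^2\mathcal D_g(x)$ by $O(r_1/R_2)$ in mean. So $\mathcal D_g(x)$ is small in probability when $x$ is uniform in a disc of radius $\asymp R_2$. By \eqref{flat}, $\mathcal D_g(x)=\mathcal D_{g\exp(Y_x/t)}(0)+o(1)$ in mean. Since $g\exp(Y_x/t)$ is uniformly distributed, \eqref{goal} follows. \qed

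\section{Stationary waves and their symmetries}

\subsection{Waves}
A \emph{system} is an ergodic measure preserving action of $\R^2$ on a standard probability space $\Omega$. A \emph{wave} is a real $w\in L^2(\Omega)$ whose spectral measure has the form $n_w(\xi)\,d\xi$ on $S^1$. The waves form a closed subspace $H$, and we write $\CP$ for the orthogonal projection onto it. Intertwining operators take waves to waves. In particular, $\CP$ is unchanged on passing to an extension of the system.

We shall prove that every wave with bounded $n_w$ is a Gaussian random variable. Applied to the linear combinations of values of a field, this gives Theorem \ref{thmC}. \emph{In this section and the next we assume that some wave with bounded $n_w$ is not Gaussian}, and we derive a contradiction.

\begin{lemma}\label{fourth}
Every wave satisfies $\E w^4=3(\E w^2)^2$. Consequently, if $h$ is bounded and $\E h=0$, the operator $v\mapsto\CP(hv)$ on $H$ has Hilbert--Schmidt norm at most $\sqrt2\,\|h\|$.
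\end{lemma}

\begin{proof}
Let $f,f'\in H\otimes\C$ have spectra in disjoint closed arcs of an open half circle. Restrict them to a typical orbit and multiply them by $\psi(x/R)$, where $\hat\psi$ is smooth and compactly supported. Call the results $f_R$ and $f'_R$. By \S\ref{circle}(ii), only frequencies $O(1/R)$ contribute to Plancherel's formula for $\int|f_R|^2|f_R'|^2$. At these frequencies the Fourier transforms of $|f_R|^2$ and $|f'_R|^2$ are evaluated asymptotically by the ergodic theorem. Letting $R\to\infty$ we obtain
\[
\E|f|^2|f'|^2=\E|f|^2\,\E|f'|^2 .
\]

By density we may assume that $w=f+\bar f$, where the spectrum of $f$ is a totally disconnected compact subset of an open half circle. Cover it by small disjoint closed arcs, and write $f=\sum f_i$ accordingly. By \S\ref{circle}(i) the products $f_i\bar f_j$ with $i\ne j$ are orthogonal. We have just seen that their norms are $\|f_i\|\|f_j\|$. As the cover is refined, their sum therefore converges in $L^2$ to a function of norm $\|f\|^2$. So $\sum|f_i|^2$ converges in $L^1$. Its limit has spectrum $\{0\}$, and is thus the constant $\|f\|^2$. Hence $\E|f|^4=2\|f\|^4$.

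By \S\ref{circle}(i) again, $f^2$, $|f|^2$ and $\bar f^2$ are orthogonal. So $\E w^4=6\,\E|f|^4=3\|w\|^4$. By polarization all fourth moments in $H$ are Gaussian, and the second assertion is Bessel's inequality.
\end{proof}

For a wave $u$, let $\CM(\Omega)$ be the set of waves on a system $\Omega$ which generate a field with the same law as that generated by $u$. This is a closed subset of $H$.

\begin{lemma}\label{compact}
There are a non-zero wave $u$ and a $\delta_1>0$ such that the balls of radius $\delta_1$ in $\CM(\Omega)$ are totally bounded, uniformly in the ball and in $\Omega$.
\end{lemma}

\begin{proof}
For a wave $w$ with variance $V$ put
\[
J(w)=e^{V/2}\,\E\cos(w+\alpha)-\cos\alpha-a(e^V-1)-a\int n_w^2 .
\]
By our assumption, some wave with bounded $n_w$ has $\E e^{iw}\ne e^{-V/2}$. We may therefore choose $\alpha$ and $a>0$ so that the supremum of $J$, over all waves on all systems, is positive.

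Along a maximizing sequence, $V$ and $\int n_w^2$ are bounded. Pass to a subsequence for which the fields converge in law and $n_w\to n$ weakly in $L^2$. By Lemma \ref{fourth}, the empirical covariances over a disc of radius $r$ have variance $O(1/r)$, uniformly along the sequence. So almost every ergodic component of the limit has spectral density $n$. One of these components is a maximizer $u$. It is non-zero because $J(u)>0$.

Let $V$ be the variance of $u$, and put
\[
\mathcal G(y)=e^{V/2}\big(y\,\E\cos(u+\alpha)-\sin(y+\alpha)\big).
\]
Then $\mathcal G'$ and $\mathcal G''$ are bounded, and $\E\,\mathcal G'(u)=0$. Varying $u$ by waves of bounded spectral density gives
\[
u=(2ae^V+4an)^{-1}\,\CP\mathcal G(u),
\]
where the first factor acts as a spectral multiplier. The same equation holds for every element of $\CM(\Omega)$.

Let $w,w'\in\CM(\Omega)$ lie within $\delta_1$ of $w_0\in\CM(\Omega)$. Put $v=w-w'$ and $\mathsf Kv=\CP(\mathcal G'(w_0)v)$. The equation and Lemma \ref{fourth} give
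\[
2a\|v\|\le\|\CP(\mathcal G(w)-\mathcal G(w'))\|\le\|\mathsf Kv\|+C\delta_1\|v\|.
\]
For small $\delta_1$ we get $a\|w-w'\|\le\|\mathsf Kw-\mathsf Kw'\|$. The Hilbert--Schmidt norm of $\mathsf K$ is uniformly bounded, and the lemma follows.
\end{proof}

In a self-joining of a system, we write $v$ and $v'$ for the two copies of a function $v$. Automorphisms act on the right, so that $v'=\kappa v$ on the graph of an automorphism $\kappa$.

\begin{proposition}\label{lie}
There is a system with $H\ne0$, and a Lie group $\CK$ of its automorphisms, with the following properties. The group $\CK$ contains the translations in its centre, and acts continuously and faithfully on $H$. There is a finite tuple $U$ of smooth vectors in $H$ such that $Y\mapsto YU$ is injective on the Lie algebra $\fk$. Every ergodic self-joining with $\|U'-U\|$ sufficiently small is the graph of some $\exp Y$, with $|Y|\ll\|U'-U\|$.
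\end{proposition}

\begin{proof}
Start from the system carrying $u$. Given $w\in\CM$ and a rational $\eps>0$, pass to an ergodic extension in which the largest $\eps$-separated subset of the $\delta_1$-ball of $\CM$ about $w$ has the greatest possible size. This is possible by Lemma \ref{compact}, and the size remains maximal in every further ergodic extension. Repeat this for all $\eps$ and for a dense set of $w$ at each stage, and take the inverse limit.

Let $\CM_0$ be the set of points of $\CM$ that can be reached from $u$ by steps shorter than $\delta_1/2$. By construction, no ergodic extension adds a point to $\CM_0$. Let $\Omega_0$ be the factor which $\CM_0$ generates. In an ergodic self-joining of $\Omega_0$ with $\|u'-u\|<\delta_1/2$, we then have $\CM_0'=\CM_0$. So the joining is the graph of an element of the centralizer $\CK_0$ of the action.

The points within a given number of steps of $u$ form a totally bounded set. By a diagonal argument, $\{\kappa\in\CK_0:\|\kappa u-u\|\le\delta_1/4\}$ is therefore compact. So $\CK_0$ is locally compact. By the Gleason--Yamabe theorem \cite{MZ}, it has an open subgroup $\CK_1$ with arbitrarily small compact normal subgroups $\mathcal N$ for which $\CK_1/\mathcal N$ is a Lie group. The translations lie in $\CK_1$, since they form a connected group.

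Choose a finite tuple $W$ from $\CM_0$ containing $u$, and $\eps<\delta_1/4$, such that the compact set $\{\|\kappa W-W\|\le\eps\}$ lies in $\CK_1$. Choose $\mathcal N$ moving $W$ by less than $\eps/10$. Let $\Omega$ be the factor generated by the $\mathcal N$-invariant waves, and let $\CK$ be the quotient of $\CK_1/\mathcal N$ which acts faithfully on it. Let $U$ be a tuple of smooth vectors within $\eps/5$ of $W$.

An ergodic self-joining of $\Omega$ with $\|U'-U\|<\eps/2$ lifts to one of $\Omega_0$ with $\|W'-W\|<\eps$. So it is the graph of an element of a fixed compact subset of $\CK$. After adding finitely many smooth vectors to $U$, the orbit map is an immersion, and only the identity in that compact set fixes $U$. The last assertion follows.
\end{proof}

\subsection{Modes}\label{modes}
We regard $\fk$ as a space of operators on the complexified smooth vectors $H^\infty$. The translations form a central subspace $\R^2$ of $\fk$, whose standard basis satisfies $E_1^2+E_2^2=-1$. Let $A\supset\R^2$ be an abelian subalgebra, and let $\mathcal R_A$ be the unital algebra of operators which it generates.

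A \emph{relation} is a polynomial $P$ in the elements of $A$ which acts as zero. Equivalently, $P$ vanishes on the joint spectrum of $A$. That spectrum is symmetric, so $P(-\,\cdot)$ is then a relation as well. For $\zeta\in A^*\otimes\C$ we write $\partial_\zeta P$ for the directional derivative.

An \emph{$l$-mode} is an $l$-linear map $c:A^l\to\fk$ which, in each variable separately, extends to a derivation $\mathcal R_A\to\mathrm{End}(H^\infty)$. Suppose that the values of $c$ commute with $A$, and let $(E_i)$ be a basis of $A$. The condition then says that, in each variable,
\begin{equation}\label{leibniz}
\sum_i\partial_iP\cdot c(\dots,E_i,\dots)=0\qquad\text{for every relation }P.
\end{equation}
In Section 6, modes will appear as the derivatives of the displacement between two nearby orbits.

For $A=\R^2$ the relation $E_1^2+E_2^2+1$ shows that an $l$-mode has the form
\[
c(x_1,\dots,x_l)=B\,x_1^\perp\cdots x_l^\perp
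\]
for some operator $B$. A non-zero homogeneous polynomial in $E_1,E_2$ is injective on $H^\infty$. So if $B\ne0$, the $l+1$ elements $BE_1^jE_2^{l-j}$ of $\fk$ are linearly independent. Thus \emph{$\R^2$ has no non-zero $l$-modes with $l\ge\dim\fk$.}

\begin{proposition}\label{algebra}
There is an abelian ideal $A\supset\R^2$ of $\fk$ such that:
\begin{itemize}
\item[(i)] for every $\zeta\ne0$, the vectors $(\partial_\zeta P)w$, with $P$ a relation and $w\in H^\infty$, span a dense subspace of $H\otimes\C$;
\item[(ii)] every $2$-mode is zero;
\item[(iii)] every $1$-mode $M$ has values in $A$, and $e^{\tau M}$ preserves the relations. For $x\in\R^2$ we have $Mx=\varrho_M\,x^\perp$, where $\varrho_M\in\mathcal R_A$ is a real function on the spectrum taking finitely many values.
\end{itemize}
\end{proposition}

\begin{proof}
Condition (i) says that the $\partial_\zeta P$ do not all vanish on a set of positive spectral measure. Call $A$ \emph{good} if it satisfies (i), and if every $n$-mode with $n\ge2$ is determined by its restriction to $\R^2$. Then $\R^2$ is good. Let $A$ be a good subalgebra of maximal dimension. Let $l$ be the largest integer for which there is a non-zero $l$-mode, and let $c$ be any $l$-mode. (If there are no non-zero modes, then (ii) and (iii) are trivial.)

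\emph{The values of $c$ lie in $A$.} The map $[a,c(b_1,\dots,b_l)]$ is an $(l+1)$-mode, so it vanishes. Then $[c(\cdots),c(\cdots)]$ is a $2l$-mode, and it vanishes too. So the span $A'$ of $A$ and the values of $c$ is abelian. We show that $A'$ is good, which forces $A'=A$.

Suppose that (i) fails for $A'$ and some $\zeta$. Then $\zeta|_A=0$, by (i) for $A$. The left side of \eqref{leibniz} is a relation of $A'$. Its derivative along $\zeta$ is $\partial_{\zeta'}P$, where $\zeta'=\zeta(c(\dots,\cdot,\dots))$. So $\zeta'=0$ by (i) for $A$, and hence $\zeta=0$.

Next let $c'$ be an $n$-mode of $A'$, with $n\ge2$, which vanishes on $\R^2$. It then vanishes on $A$. If $c'\ne0$, we obtain a non-zero multilinear map on $A$ by substituting $c$ into some of the variables of $c'$. Do this in as few variables as possible. In each of these variables the derivation defined by $c'$ kills $\mathcal R_A$, by minimality, and so it is $\mathcal R_A$-linear. The composite is therefore a mode of $A$. It has at least $n+l-1>l$ variables, which is impossible. So $A'$ is good.

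\emph{The role of the circle.} Let $M=c(\cdot,b_2,\dots,b_l):A\to A$. As a derivation of the polynomial algebra of $A$, it preserves the relations. Hence so does $e^{\tau M}$, and
\[
(e^{\tau M}E_1)^2+(e^{\tau M}E_2)^2=-1\qquad(\tau\in\C).
\]
The left side factors. So at each point of the spectrum, the exponential polynomial $e^{\tau M}(E_1+iE_2)$ has no zeros in $\C$, and it has modulus one for real $\tau$. It therefore equals $e^{i\varrho\tau}(E_1+iE_2)$, where $\varrho$ is real and $i\varrho$ is an eigenvalue of $M$. With the appropriate orientation this says that $Mx=\varrho x^\perp$, and $\varrho$ takes finitely many values.

Suppose that $l\ge2$. Taking $b_2=\dots=b_l=y\in\R^2$, we see that $B(y^\perp)^{l-1}$ is a finite-valued function $\varrho_y$ for every $y$. Then $\varrho_{E_1}E_1^{l-1}=\pm\varrho_{E_2}E_2^{l-1}$. Since the spectral measure of $\R^2$ has no atoms, both sides vanish, and so $B=0$. As $A$ is good, this gives $c=0$ for every $l$-mode $c$, contrary to the choice of $l$. Thus $l=1$, which proves (ii) and (iii). Finally, $a\mapsto[Y,a]$ is a $1$-mode for each $Y\in\fk$, so $A$ is an ideal.
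\end{proof}

Let $\fm$ be the space of $1$-modes, and let $\fm_1$ consist of those which vanish on $\R^2$. Put $m=\dim\fm/\fm_1$. Let $\mathsf e_1,\dots,\mathsf e_n$ be the minimal idempotents of the unital algebra generated by the $\varrho_M$. Then
\begin{equation}\label{mn}
n\ge\max(m,1).
\end{equation}

Derivations of $\mathcal R_A$ into itself kill idempotents, and hence kill each $\varrho_M$. By composing $1$-modes we see that $\mathsf e_ix\in A$ for all $x\in\R^2$. The automorphism $\exp(\mathsf e_ix)$ acts as the translation by $x$ on $\mathsf e_iH$, and trivially on the other $\mathsf e_jH$. By the ergodic theorem, \emph{the factors generated by the spaces $\mathsf e_iH$ are independent}. For each $i$, choose a smooth unit vector $w_i\in\mathsf e_iH$ with bounded spectral density, and adjoin it to $U$.

\section{Counting orbit patterns}

We now count the patterns which $U$ displays on a large box, up to a small error. Lemma \ref{fourth} forces there to be many of them. On the other hand, we follow two nearby orbits as they separate, as in Ratner's work on horocycle flows \cite{Rat}. Proposition \ref{algebra} will show that they can separate in too few ways.

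\subsection{Joinings of the action of $A$}
Let $\fc$ be the centralizer of $A$ in $\fk$. For an ergodic self-joining $\nu$ of the action of $A$, put $e(\nu)=\|U'-U\|$. Define an operator $D_\nu$ on $H$ by
\[
\langle D_\nu v,w\rangle=\int(v'-v)w\,d\nu ,
\]
and extend this pairing bilinearly to $H\otimes\C$. Let $\Pi$ be the projection onto the span of the entries of $U$ and $\fk U$.

\begin{lemma}\label{joinings}
To each such $\nu$ one can attach a $Y_\nu\in\fc$ so that, for every smooth vector $v$,
\[
\|v'-v-Y_\nu v\|\ll_v e(\nu)^2 .
\]
Moreover $\|D_\nu U\|\le e(\nu)\ll\|\Pi D_\nu U\|$.
\end{lemma}

\begin{proof}
If $e(\nu)$ is bounded below, take $Y_\nu=0$ and note that $\langle D_\nu U,U\rangle=-e(\nu)^2/2$.

Suppose that $e(\nu)$ is small, and decompose $\nu$ into $\R^2$-ergodic joinings. By Proposition \ref{lie}, three quarters of these are graphs of elements $\kappa$ within $O(e(\nu))$ of the identity. The group $\exp A$ permutes the graphs by conjugating $\kappa$. By ergodicity almost all components are graphs, and $L=\Ad(\kappa)|_A$ is constant. Conjugation by $\exp a$ multiplies $\kappa$ by $\exp(a-L^{-1}a)$.

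If $L\ne1$, the law of $\kappa$ is thus invariant under translation by a non-trivial one-parameter group. This is impossible, since most of its mass lies in a very small neighbourhood of the identity. So $L=1$. Then every component is $A$-invariant, and $\nu$ is the graph of a single $\exp Y_\nu$, with $Y_\nu\in\fc$ and $|Y_\nu|\asymp e(\nu)$. Both claims follow from Taylor's formula.
\end{proof}

\subsection{Linearization}
Write $a=(x,y)$ for elements of $A$, with $x\in\R^2$ and $y$ in a fixed complement. Let $\Box$ be the cube $[-1,1]^{\dim A}$, and put $\Lambda(x,y)=(Rx,Sy)$, where $R\ge S$. Norms of functions on boxes are normalized $L^2$-norms. Let $G_1$ be the group generated by $\exp\fm_1$. It preserves the relations and fixes $\R^2$ pointwise.

We realize $\Omega$ as a compact metric space on which $A$ acts continuously. Only countably many functions $h$ on $\Omega$ occur below, and each is in some $L^p$ with $p>1$. Apply the Dunford--Zygmund ergodic theorem for rectangles \cite{Kr} and Egorov's theorem. They give a set $\Omega_*$ of measure at least $\frac34$ such that, for each of these $h$,
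\begin{equation}\label{generic}
h(\omega e^{L\Lambda b})\to\E h\quad\text{weakly in $b\in A$, uniformly for $\omega\in\Omega_*$,}
\end{equation}
as $S\to\infty$ and $L\to1$ in $G_1$. The factor $L$ is harmless, because $\Lambda^{-1}L\Lambda\to1$.

\begin{proposition}\label{linear}
There is a constant $C$ with the following property. Let $K\ge2$ and $\eta>0$. Let $\delta$ be small enough, and then let $R_0$ be large enough. Suppose that $R\ge S\ge R_0$, that $\omega,\omega'\in\Omega_*$, and that $L,L'\in G_1$ are within $1/R_0$ of the identity. Write
\[
v(b)=v(\omega e^{L\Lambda b}),\qquad v'(b)=v(\omega'e^{L'\Lambda b}).
\]
If $\|U'-U\|_\Box\le\delta$, then there is a polynomial $c:A\to\fc$, of degree at most $C$ and with coefficients at most $C\delta$, such that
\[
\|v'-v-c(b)v\|_{\frac12\Box}\le\eta\delta
\]
for $v=U$ and for its derivatives along a basis of $\fk$. If $R=S$, this holds on $K\Box$, and $c(b)=Y+Mb$ with $Y\in\fc$ and $M\in\fm$.
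\end{proposition}

\begin{proof}
In Steps 1 to 3 we fix $\delta$ and consider a sequence of such data, indexed by $j$, with $R_0\to\infty$.

\emph{Step 1: conservation laws.} Along a subsequence, the joint distribution of $(b,\omega e^{L\Lambda b},\omega'e^{L'\Lambda b})$ converges to a measure $db\,\nu_b$. By \eqref{generic}, the $\nu_b$ are self-joinings of the action of $A$. Apply the ergodic theorem to them, and let $r_j\to\infty$ slowly. For most $b$, the empirical measure of the pair of orbits over the cube of side $r_j$ about $\Lambda b$ is then within $o(1)$ of an ergodic joining $\nu_j(b)$. Write $D_j(b)$, $e_j(b)$ and $Y_j(b)$ for the associated objects.

Waves lie in $L^4$. Approximating them in $L^3$ by continuous functions and using \eqref{generic}, we see that the average of $v'w$ over the small cube equals $\int v'w\,d\nu_j(b)+o(1)$ in $L^{3/2}_{\rm loc}(db)$.

Let $P$ be a relation and let $v,w$ be smooth. As functions of $a=\Lambda b$, both $v'$ and $w$ are annihilated by $P(\pm\partial)$, because $L$ and $L'$ preserve the relations. Lagrange's identity expresses $v'P(\partial)w-wP(-\partial)v'$ as the divergence of a current which is bilinear in the derivatives of $v'$ and $w$. This current is therefore divergence free. The mean of its $i$-th component under any joining is $\int v'\cdot(\partial_iP)w$.

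Now average over the small cubes and rescale. With $\nabla^j=(\frac SR\nabla_x,\nabla_y)$, we obtain
\begin{equation}\label{conserve}
\sum_i\nabla_i^j\,\langle D_jv,(\partial_iP)w\rangle\to0\quad\text{in }H^{-1}_{\rm loc}.
\end{equation}
The convergence holds at first in $W^{-1,3/2}_{\rm loc}$, and it improves by interpolation since $\|D_j\|\le2$. For $P=E_1^2+E_2^2+1$ only $x$-derivatives occur, so \eqref{conserve} holds also with $\nabla_x$ in place of $\nabla^j$.

\emph{Step 2: ellipticity.} Let $\eps>0$. For each complex unit vector $\zeta$, Proposition \ref{algebra}(i) lets us approximate a basis of the range of $\Pi$ by combinations of vectors $(\partial_\zeta P)w$. The approximation persists for nearby $\zeta$. By compactness, finitely many pairs $(P,w)$ serve for all $\zeta$. Let $\CL(\zeta)h$ be the list of the corresponding numbers $\langle h,(\partial_\zeta P)w\rangle$, which is linear in $\zeta$. Then
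\begin{equation}\label{elliptic}
\|\Pi h\|\le\eps\|h\|+C_\eps|\zeta|^{-1}|\CL(\zeta)h|\qquad(h\in H\otimes\C,\ \zeta\ne0).
\end{equation}
By \eqref{conserve}, $\CL(\nabla^j)D_jU\to0$ in $H^{-1}_{\rm loc}$. Since $\R^2$ also satisfies (i), the same statements hold for the variables $x$ alone.

\emph{Step 3: a Carleman estimate when $R=S$.} Let $\chi$ be a test function and let $\zeta$ be real. Apply \eqref{elliptic}, with $ik-\zeta$ in place of $\zeta$, to the Fourier transform of $\chi e^{\zeta\cdot b}D_jU$ at the frequency $k$. For a small fixed $\eps$, Lemma \ref{joinings} allows us to absorb the first term on the right. So any weak limit $\sigma$ of the bounded functions $e_j^2$ satisfies
\[
\int\chi^2e^{2\zeta\cdot b}\sigma\ll|\zeta|^{-2}\int|\nabla\chi|^2e^{2\zeta\cdot b}\sigma .
\]

Let $\tau$ be large. For $|b_0|\ge\frac12$, take $\chi$ to be a bump of radius $\tau^{-1/2}$ about $b_0$, and take $\zeta=-\tau b_0/|b_0|$. On the support of $\chi$ we have $\zeta\cdot b=-\tau|b|+O(1)$. Integration over $b_0$ gives
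\[
\int_{|b|\ge3/4}e^{-2\tau|b|}\sigma\ll\tau^{-1}\int e^{-2\tau|b|}\sigma .
\]
For a large fixed $\tau$, it follows that the last integral is $\ll\int_\Box\sigma\ll\delta^2$. Hence $\limsup\|e_j\|_{2K\Box}\ll_K\delta$.

\emph{Step 4: the limit $\delta\to0$.} Suppose that the proposition fails for a sequence $\delta\to0$. For each $\delta$, choose a counterexample so far along its sequence that all the errors above are $o(\delta^2)$, and drop the index $j$. Let $\mathcal O$ be the interior of $2K\Box$ if $R=S$, and of $\Box$ otherwise. Then $DU/\delta$ is bounded in $L^2(\mathcal O)$.

We claim that $\Pi DU/\delta$ is precompact in $L^2_{\rm loc}(\mathcal O)$. Multiply it by a cutoff and consider a large frequency $k=(k_x,k_y)$. If $|k_y|\ge|k_x|$, apply \eqref{elliptic} with $\zeta=(\frac SRk_x,k_y)$. Otherwise apply its version in the variables $x$. We find that the frequencies $|k|\ge\mathsf k$ contribute $O(\eps+C_\eps/\mathsf k)+o(1)$ to the norm. Since $\eps$ is arbitrary, the claim follows.

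By Lemma \ref{joinings}, $e^2/\delta^2$ is therefore locally uniformly integrable. Since $e$ is bounded and tends to zero in measure, $e^2=o(\delta)$ in $L^2_{\rm loc}$. Along a subsequence, $Y/\delta$ thus converges in $L^2_{\rm loc}$ to some $c_*:\mathcal O\to\fc$, and $Dv/\delta\to c_*v$ for each smooth $v$. We have $\|c_*\|_\Box\ll1$, with a constant independent of $K$ and $\eta$. We may also assume that $\nabla^j\to\nabla^*=(\epsilon\nabla_x,\nabla_y)$, where $0\le\epsilon\le1$.

In the limit, \eqref{conserve} says that $\nabla^*c_*$ satisfies \eqref{leibniz}. So, after mollification, $(\nabla^*)^2c_*$ is a $2$-mode of $A$, and it vanishes. Likewise $\nabla_x^lc_*$ is an $l$-mode of $\R^2$, and it vanishes for $l=\dim\fk$. Hence $c_*$ is a polynomial of bounded degree. If $R=S$, it is affine with linear part in $\fm$. Finally, Step 1 and Lemma \ref{joinings} give $v'-v-\delta c_*(b)v=o(\delta)$ in $L^2_{\rm loc}(\mathcal O)$. This contradicts the choice of the counterexamples.
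\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Below, $C$ denotes constants independent of $K$. Fix a large $K$, then a small $\eta$, and then $\delta$ and $R_0$ as in Proposition \ref{linear}. A \emph{cell of type $(R,S)$} is a set of points $\omega\in\Omega_*$, each equipped with an $L_\omega\in G_1$, whose patterns $b\mapsto U(\omega e^{L_\omega\Lambda b})$ are within $\delta$ of one another on $\Box$. By separability, a set of measure at least $\frac12$ is covered by finitely many cells of type $(R_0,R_0)$ with all $L_\omega=1$.

\emph{A cell of type $(R,R)$ is covered by $CK^m$ cells of type $(KR,KR)$.} Fix a point $\omega$ of the cell. For any other point $\omega'$, Proposition \ref{linear} gives $c(b)=Y+Mb$. Write $M=M_0+M_1$, with $M_1\in\fm_1$ and $M_0$ in a fixed complement of dimension $m$. Replace $L_{\omega'}$ by $L_{\omega'}\exp(-M_1/R)$. By Taylor's formula and \eqref{generic}, the new pattern of $\omega'$ is within $\delta/4$ of
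\[
U+(Y+M_0b)U
\]
on $K\Box$. We have $|Y|,|M_0|\le C\delta$. It is enough to specify $Y$ to within $\delta/C$ and $M_0$ to within $\delta/(CK)$, which proves the claim.

We apply this for $R=R_0,KR_0,K^2R_0,\dots$ in turn. The corrections to $L_\omega$ form a geometric series, so $|L_\omega-1|\le C\delta/R_0$ throughout.

\emph{If $R\ge S\ge KR_0$, a cell of type $(R,S)$ is covered by $C$ cells of type $(R/2,S/K)$.} Restricting to the thinner box multiplies the error $\eta\delta$ of Proposition \ref{linear} by at most $K^{\dim A}$, and we have chosen $\eta$ after $K$. So it is enough to specify the coefficients of $c$ to within $\delta/C$.

Apply the first step $j$ times and then the second step $j$ times. We obtain $O((CK^m)^j)$ cells of type $(R,R_0)$, where $R=(K/2)^jR_0$. On a box of this type, $L_\omega$ moves points by at most $C\delta$. So we may replace $L_\omega$ by the identity, at the cost of replacing $\delta$ by $C\delta$. Thus a set of measure at least $\frac12$ is covered by $O((CK^m)^j)$ sets of the form
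\begin{equation}\label{ball}
\{\omega:\ \|U(\omega e^{\Lambda b})-g(b)\|_\Box\le C\delta\},
\end{equation}
where $g$ is a fixed function.

We now bound the measure of these sets. Slice $\Box$ into the squares on which $y$ is constant. Let $j$ be large, and discard a set of $\omega$ of measure at most $\frac14$. By the ergodic theorem, we may then assume that every $w_i$ has norm at least $0.9$ on nine tenths of the slices. Let $g_i$ be the entry of $g$ corresponding to $w_i$, normalized to have norm one on each slice. If $\omega$ lies in \eqref{ball}, then on at least a third of the slices
\[
\langle w_i,g_i\rangle\ge\tfrac12\qquad(i=1,\dots,n).
\]

For a fixed slice, $\langle w_i,g_i\rangle$ is a wave in $\mathsf e_iH$. Its variance is $O(1/R)$. Indeed $w_i$ has bounded spectral density, and $\int_{S^1}|\hat f|^2\ll R\int|f|^2$ for every $f$ supported in a square of side $2R$. By Lemma \ref{fourth}, each of the $n$ events has probability $O(R^{-2})$, and they are independent. By Fubini's theorem, the remaining part of the set \eqref{ball} has measure $O(R^{-2n})$. Therefore
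\[
1\ll(CK^m)^j(K/2)^{-2nj}\qquad\text{as }j\to\infty .
\]
By \eqref{mn} this is false when $K$ is large. So every wave with bounded spectral density is Gaussian. \qed

\section{The nodal count}

We now prove Theorem \ref{main}. By Theorems \ref{thmB} and \ref{thmC}, almost every ergodic component of every limit of $\phi_g$ is the random wave. So $\phi_g$ converges to the random wave in law. The same holds when $g$ is uniform among the frames over $\mathcal U$. Indeed, any limit is then stationary and absolutely continuous with respect to the law of the random wave, which is ergodic.

Fix a large $R$. Call a nodal domain \emph{small} if its lifts to $\mathbb H$ have diameter less than $R/t$, and \emph{large} otherwise. By the Faber--Krahn inequality, applied on a torsion-free finite cover, every nodal domain has area $\gg t^{-2}$.

\subsection{Large domains}
A lift of a large domain contains a point $z$ such that every circle about $z$ of radius $\rho/t$, with $\rho<R/3$, meets that lift. The mean of $\phi$ over such a circle is $(J_0(\rho)+o(1))\phi(z)$. When this has the opposite sign to $\phi(z)$, the circle must meet the boundary of the domain. This happens for a set of $\rho$ of measure $\gg R$. Small balls in $\mathbb H$ project to $\bX$ with bounded multiplicity. So the boundary of a large domain has length $\gg R/t$.

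By the theorem of Donnelly and Fefferman \cite{DF}, the whole nodal set has length $O(t)$. Hence there are $O(t^2/R)$ large domains.

\subsection{Small domains}
For a function $f$ on $\R^2$, let $\mathcal V(f)$ be its nodal domain containing the origin. Put $n_R(f)=1/\Area(\mathcal V(f))$ if $\mathcal V(f)$ has diameter less than $R$, and $n_R(f)=0$ otherwise. When $f=\phi_g$, we measure the area and the diameter in the rescaled hyperbolic metric, which tends to the Euclidean one.

By Faber--Krahn, only $o(t^2)$ small domains come within $R/t$ of $\partial\mathcal U$ or of an elliptic point. So the number of small domains in $\mathcal U$ is
\[
t^2\Area(\mathcal U)\,\E\,n_R(\phi_g)+o(t^2),
\]
where $g$ is uniform over $\mathcal U$.

Almost surely, zero is a regular value of the random wave $f$. Its bounded nodal domains are then stable under small $C^1$ perturbations. So for all but countably many $R$, the functional $n_R$ is almost surely continuous at $f$. By Faber--Krahn, the $n_R(\phi_g)$ are uniformly bounded. Hence $\E\,n_R(\phi_g)\to\E\,n_R(f)$.

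As $R\to\infty$, the quantity $\E\,n_R(f)$ increases to the mean number of bounded nodal domains of $f$ per unit area, which is $c/4\pi$. Together with the bound for the large domains, this gives the count in $\mathcal U$, and in particular in $\bX$.

Finally, let $\phi$ be even under a reflection $\sigma$. A small inert domain lies in the set where $d(z,\sigma z)\le R/t$, and this set has area $o(1)$. So there are $o(t^2)+O(t^2/R)$ inert domains. Since $R$ is arbitrary, $N_{\rm split}(\phi)\sim N(\phi)$. \qed

\end{document}
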